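\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\di}{\operatorname{div}}
\newcommand{\dt}{\frac{d}{dt}}

\title[Weak solutions for the compressible multi-fluid model]
{Global weak solutions for the non-conservative compressible multi-fluid model without Korteweg terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the viscous multi-fluid model, each compressible phase has its own velocity and is driven by the non-conservative force $\alpha_i\nabla p_i$. For large data in several space dimensions, global weak solutions were known when third-order Korteweg terms are added to the momentum equations. We prove that they exist without these terms. The result holds on the torus in every dimension, for any number of phases and all adiabatic exponents $\gamma_i\ge1$, with a common pressure or a capillary pressure law, and with interphase friction. Vacuum is allowed, and the solutions satisfy the energy inequality. From compressible flow in porous media we borrow the use of one enthalpy per phase and of a global pressure. We combine it with a Galerkin scheme that preserves the Bresch--Desjardins entropy.
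\end{abstract}
\maketitle

\section{Introduction}

Gas--liquid flows in pipelines, wells and reactor cooling circuits are computed with averaged models, in which every phase fills a fraction of the volume at each point and moves with its own velocity. These models are derived in \cite{IH}, and their mathematical theory is surveyed in \cite{BDGGH,WYZ}. The pressure force on phase $i$ is the product $\alpha_i\nabla p_i$ of a volume fraction and a pressure gradient, so it is not in divergence form.

When all phases share one velocity, these forces add up to a gradient. Global weak solutions are then known for several closure laws \cite{BMZ,NP,VWY}.

Much less is known with one velocity per phase. Bresch, Desjardins, Ghidaglia and Grenier \cite{BDGG} obtained global weak solutions on the three-dimensional torus for two phases with a common pressure, adiabatic exponents in $(1,6)$, and viscosities proportional to the partial masses $n_i=\alpha_i\rho_i$. Their momentum equations contain Korteweg terms $\sigma_in_i\nabla\Delta n_i$ with $\sigma_i>0$, which give control of second derivatives of the masses. Bresch, Huang and Li \cite{BHL} removed these terms in one space dimension. In three dimensions, global strong solutions near a constant state are studied in \cite{CWYZ} with Korteweg terms and in \cite{EWW} with unequal pressures. To our knowledge, existence for large data without Korteweg terms has remained open in every dimension $d\ge2$, even for two phases with a common pressure.

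For a single fluid with the same viscosity law, existence was proved by Vasseur and Yu \cite{VY} and by Li and Xin \cite{LX}. They use the entropy of Bresch and Desjardins \cite{BD} and an estimate of Mellet and Vasseur \cite{MV}. The latter integrates the pressure gradient by parts, a step that does not carry over directly to $\alpha_i\nabla p_i$.

We prove here that the multi-fluid model without Korteweg terms has global finite-energy weak solutions in every dimension. We also allow any number of phases, all exponents $\gamma_i\ge1$, capillary pressures and linear interphase friction.

Our starting point is the analysis by B.~Saad and M.~Saad \cite{SS} of a finite volume scheme for compressible two-phase Darcy flow, which builds on \cite{KS}. Their model has the closure relations of the two-fluid model, with Darcy's law in place of the momentum balance. They multiply each mass balance by the enthalpy $g_i=\int dp_i/\rho_i$ of its own phase, in a scheme designed so that the rule $\rho_i\nabla g_i=\nabla p_i$ survives discretization. The resulting bounds on $\nabla p_i$ degenerate where the phase is absent, and a global pressure \cite{CJ} turns them into non-degenerate ones. Pressures and saturations are then recovered from the masses by inverting the closure.

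We follow these steps in the presence of inertia. The physical energy no longer controls any pressure gradient. However, the mass balance is parabolic when written with the effective velocity $w_i=u_i+\kappa\nabla\log n_i$, and multiplying it by $g_i$ gives bounds of the same degenerate type. For two phases with a common pressure, a computation of this kind appears in \cite{BDGG}. The effective velocity and the entropy attached to it come from \cite{BD,BDZ,J}, the cubic damping from \cite{VY}, and the renormalization in the velocity from Lacroix-Violet and Vasseur \cite{LVV}. What we add is a damping of $w_i$ that keeps the approximate masses bounded above and below with no higher-order term. Its limit never has to be identified, and a slowly varying truncation restores the energy inequality that it would otherwise destroy.

Section \ref{sec:model} presents the model and its weak solutions. Section \ref{sec:scheme} gives the scheme and the main theorem, and Section \ref{sec:lemmas} three preliminary lemmas. A priori estimates are derived in Section \ref{sec:est}, and approximate solutions are built in Section \ref{sec:exist}. Sections \ref{sec:compact} and \ref{sec:limit} treat compactness and the passage to the limit.

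\section{Formulation of the continuous problem}\label{sec:model}

Let $\Omega=\R^d/\mathbb{Z}^d$ with $d\ge1$, let $T>0$, and put $Q_T=(0,T)\times\Omega$. We write $(\nabla u)_{kl}=\partial_lu_k$ and $(\di A)_k=\sum_l\partial_lA_{kl}$. The symmetric part of a matrix $A$ is $A^s$, and $D(u)=(\nabla u)^s$.

There are $N\ge2$ phases. Phase $i$ has volume fraction $\alpha_i$, density $\rho_i\ge0$, pressure $p_i$, partial mass $n_i$ and velocity $u_i$. The balances of mass and momentum are
\begin{gather}
\partial_tn_i+\di(n_iu_i)=0,\label{mass}\\
\partial_t(n_iu_i)+\di(n_iu_i\otimes u_i)-\di\big(2\nu_in_iD(u_i)\big)=G_i.\label{mom}
\end{gather}
The force consists of pressure, a body force $b$ and friction:
\begin{equation}\label{force}
G_i=-\alpha_i\nabla p_i+n_ib+\sum_jK_{ij}(n)(u_j-u_i).
\end{equation}
Let $\cS=\{\alpha\in\R_+^N:\sum_i\alpha_i=1\}$. The system is closed by
\begin{equation}\label{closure}
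\alpha\in\cS,\qquad n_i=\alpha_i\rho_i,\qquad p_i=P_i(\rho_i),\qquad
p_i-p_j=\partial_iF(\alpha)-\partial_jF(\alpha),
\end{equation}
where $F$ is a capillary potential, as in \cite{CGM}. The initial conditions are $n_i(0)=n_i^0$ and $(n_iu_i)(0)=m_i^0$.

\subsection{Assumptions and weak solutions}

We define the internal energy $H_i$ and the enthalpy $g_i$ of phase $i$, and the energy $E$ of the mixture, by
\begin{equation}\label{energy}
H_i(\rho)=\rho\int_1^\rho\frac{P_i(z)}{z^2}\,dz,\qquad g_i=H_i'(\rho_i),\qquad
E(n)=\sum_i\alpha_iH_i(\rho_i)+F(\alpha).
\end{equation}
Lemma \ref{lem:closure} will show that $E$ depends on $n$ only. Since $H_i''=P_i'/\rho$, we have, where the masses are positive,
\begin{equation}\label{chain}
\rho_i\nabla g_i=\nabla p_i,\qquad n_i\nabla g_i=\alpha_i\nabla p_i.
\end{equation}
Our assumptions are the following.
\begin{itemize}
\item[(H1)] $P_i\in C^1(0,\infty)$ is positive, $P_i(0)=0$, and $1\le\rho P_i'(\rho)/P_i(\rho)\le\gamma$ for some constant $\gamma$.
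\item[(H2)] $F$ is $C^2$ in a neighbourhood of $\cS$ and convex on $\cS$.
\item[(H3)] The $\nu_i$ are positive constants and $b$ is continuous on $[0,T]\times\Omega$. The functions $K_{ij}=K_{ji}$ are Lipschitz on $\R_+^N$, and $0\le K_{ij}(n)\le k\min(n_i,n_j)$ for some constant $k$.
\item[(H4)] $n_i^0\ge0$, $\sqrt{n_i^0}\in H^1(\Omega)$ and $E(n^0)\in L^1(\Omega)$. Moreover $m_i^0=0$ where $n_i^0=0$, and $|m_i^0|^2/n_i^0\in L^1(\Omega)$, the quotient being $0$ on that set.
\end{itemize}
By (H1), $P_i$ is an increasing homeomorphism of $\R_+$ and $P_i(\rho)/\rho$ is nondecreasing. Hence $H_i$ is continuous on $\R_+$, with $H_i(0)=0$ and $H_i\ge-P_i(1)$. Adding a constant to $F$, we may assume that $F\ge\max_iP_i(1)$ on $\cS$, so that $E\ge0$.

\begin{remark}
The model of \cite{BDGG} with $\sigma_i=0$ corresponds to $N=2$, $F$ constant and $P_i(\rho)=a_i\rho^{\gamma_i}$. The capillary law $p_g-p_l=p_c(\alpha_l)$ of \cite{SS}, with $p_c$ nonincreasing and $C^1$, corresponds to $F=-\int_0^{\alpha_l}p_c$. Stiffened gas laws $a_i\rho^{\gamma_i}-c_i$ with a common pressure correspond to $F=\sum_ic_i\alpha_i$. An admissible friction is $K_{ij}=k_{ij}n_in_j/\sum_ln_l$.
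\end{remark}

\begin{definition}[Weak solutions]\label{def}
A weak solution is a family of measurable functions $(\alpha_i,\rho_i,p_i,n_i,u_i)$ that satisfies \eqref{closure} almost everywhere and has the following properties.
\begin{enumerate}
\item $n_i\in C([0,T];L^1)$, $\sqrt{n_i}\in L^\infty(0,T;H^1)$, $\sqrt{n_i}u_i\in L^\infty(0,T;L^2)$, and
\[
\sqrt{1+p_i}\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1).
\]
\item There is $\TT_i\in L^2(Q_T)$ such that, in the sense of distributions,
\begin{equation}\label{compat}
\nabla(n_iu_i)=\sqrt{n_i}\,\TT_i+2\sqrt{n_i}u_i\otimes\nabla\sqrt{n_i}.
\end{equation}
\item Equation \eqref{mass} holds in the sense of distributions, $n_i(0)=n_i^0$, and for all $\varphi\in C_c^\infty([0,T)\times\Omega)^d$,
\begin{equation}\label{weak}
\int_\Omega m_i^0\cdot\varphi(0)+\int_{Q_T}\Big(n_iu_i\cdot\partial_t\varphi+\big(n_iu_i\otimes u_i-2\nu_i\sqrt{n_i}\,\TT_i^s\big):\nabla\varphi+G_i\cdot\varphi\Big)=0.
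\end{equation}
\item With $\mathcal E_0=\int_\Omega\big(\sum_i|m_i^0|^2/(2n_i^0)+E(n^0)\big)$, we have for almost every $t$
\begin{multline}\label{EI}
\int_\Omega\Big(\sum_i\tfrac12n_i|u_i|^2+E(n)\Big)(t)
+\int_{Q_t}\Big(\sum_i2\nu_i|\TT_i^s|^2+\tfrac12\sum_{i,j}K_{ij}|u_i-u_j|^2\Big)\\
\le\mathcal E_0+\sum_i\int_{Q_t}n_iu_i\cdot b.
\end{multline}
\end{enumerate}
\end{definition}

As in \cite{LVV}, the tensor $\TT_i$ stands for $\sqrt{n_i}\nabla u_i$. Property (1) gives $\nabla p_i\in L^1(Q_T)$, so $\alpha_i\nabla p_i$ is an ordinary product of functions.

\section{The Galerkin scheme}\label{sec:scheme}

\subsection{Notation and regularized data}

Set $\kappa=\min_i\nu_i$ and $q=d+3$. The scheme has three parameters: an integer $M$, a number $\delta\in(0,1]$, and $\e\in(0,1/2]$ with $\e\kappa(2+\sqrt d)^2\le1$. The letter $C$ denotes constants that depend only on $T$, $d$ and the data in (H1)--(H4). Let $X_M$ be the space of $\R^d$-valued trigonometric polynomials of degree at most $M$.

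We make the pressure laws linear at high density. With $\chi(r)=\min(1,(2-r)^+)$, define $P_i^\e$ by $P_i^\e=P_i$ on $[0,1/\e]$ and
\[
\frac{\rho\,(P_i^\e)'(\rho)}{P_i^\e(\rho)}=1+\chi(\e\rho)\Big(\frac{\rho P_i'(\rho)}{P_i(\rho)}-1\Big).
\]
These laws satisfy (H1) with the same $\gamma$. For some finite $A_\e$ they also satisfy
\begin{equation}\label{trunc}
P_i^\e\le P_i,\qquad P_i^\e(\rho)\le A_\e\rho\qquad(\rho\ge0).
\end{equation}
For approximate solutions, $\alpha_i$, $\rho_i$, $p_i$, $g_i$ and $G_i$ are always computed with the laws $P_i^\e$. The corresponding energy is denoted by $E_\e$.

Let $J_\e$ be a standard mollifier. We use the smooth initial data
\[
n_i^{0,\e}=(1-\e)J_\e*n_i^0+\e,\qquad m_i^{0,\e}=(1-\e)J_\e*m_i^0,\qquad
w_i^{0,\e}=\frac{m_i^{0,\e}+\kappa\nabla n_i^{0,\e}}{n_i^{0,\e}}.
\]

\subsection{The coupled scheme}

We look for $w_i\in C^1([0,T];X_M)$ and positive functions $n_i$, smooth in $x$ and $C^1$ in $t$, such that
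\begin{equation}\label{S1}
\partial_tn_i+\di(n_iw_i)=\kappa\Delta n_i,\qquad u_i:=w_i-\kappa v_i,\qquad v_i:=\nabla\log n_i,
\end{equation}
and, for every $\varphi\in X_M$,
\begin{gather}
\dt\int_\Omega n_iu_i\cdot\varphi-\int_\Omega\big(n_iu_i\otimes u_i-2\nu_in_iD(u_i)\big):\nabla\varphi=\int_\Omega f_i\cdot\varphi,\label{S2}\\
f_i=G_i-\e n_i|u_i|^2u_i-\delta|w_i|^{q-2}w_i.\notag
\end{gather}
Initially $n_i=n_i^{0,\e}$, and $w_i$ is the orthogonal projection of $w_i^{0,\e}$ on $X_M$.

Equation \eqref{S1} is exactly the mass balance \eqref{mass}. Its gradient is
\begin{equation}\label{veq}
\partial_t(n_iv_i)+\di(n_iv_i\otimes u_i)=-\di(n_i\nabla u_i^T).
\end{equation}
Adding $\kappa$ times \eqref{veq} shows that \eqref{S2} is equivalent to
\begin{equation}\label{S3}
\int_\Omega n_i\big(\partial_tw_i+(u_i\cdot\nabla)w_i\big)\cdot\varphi
+\int_\Omega n_i\big(2\nu_iD(u_i)-\kappa\nabla u_i^T\big):\nabla\varphi=\int_\Omega f_i\cdot\varphi.
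\end{equation}
Since $w_i$ itself is an admissible test function, the entropy computation can be carried out exactly on the scheme.

\begin{theorem}\label{thm}
Assume {\rm(H1)--(H4)}. Then \eqref{mass}--\eqref{closure} has a weak solution in the sense of Definition \ref{def}. More precisely, there is a choice $\delta=\delta(\e)$ with the following property. The scheme \eqref{S1}--\eqref{S2} has a solution for all large $M$. When $M\to\infty$ and then $\e\to0$ along subsequences, its masses and momenta converge in $L^1(Q_T)$ to those of a weak solution.
\end{theorem}

The theorem does not cover constant viscosities or domains with boundary, and it makes no claim of uniqueness.

\section{Preliminary lemmas}\label{sec:lemmas}

The first two lemmas concern the closure. They also apply to the laws $P_i^\e$, with constants independent of $\e$. We call $(\alpha,p)\in\cS\times\R_+^N$ a \emph{state} of $n\in\R_+^N$ if \eqref{closure} holds with $\rho_i=P_i^{-1}(p_i)$. The role of global pressure is played by
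\[
\Pi(p)=\max_{a\in\cS}\big(a\cdot p-F(a)\big),
\]
which is the equivalent pore pressure of poromechanics \cite{Co}. The form $D^2F(\alpha)$ is nonnegative on vectors $\zeta$ with $\sum_l\zeta_l=0$. For such vectors the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\Big|\sum_l(\partial_{il}F-\partial_{jl}F)(\alpha)\,\zeta_l\Big|^2\le C\,D^2F(\alpha)(\zeta,\zeta).
\end{equation}

\begin{lemma}[Inversion of the mass map]\label{lem:closure}
\leavevmode
\begin{enumerate}
\item Every $n\in\R_+^N$ has a state. The vector $p=p(n)$ is unique and continuous. The fraction $\alpha_i$ is unique and continuous where $p_i>0$, in particular where $n_i>0$. The product $\alpha_ip_i$ is continuous on $\R_+^N$ and vanishes where $n_i=0$.
\item $E(n)$ does not depend on the state. It is continuous and convex, and $p_i\le C(1+E(n))$.
\item On $(0,\infty)^N$ the state is a $C^1$ function of $n$, and $\partial_iE=g_i$.
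\end{enumerate}
\end{lemma}

\begin{proof}
For $n\in(0,\infty)^N$ and $\alpha$ in the relative interior of $\cS$, put
\[
\Phi(n,\alpha)=\sum_i\alpha_iH_i(n_i/\alpha_i)+F(\alpha),\qquad\rho_i=n_i/\alpha_i.
\]
As a function of $\alpha_i$, the $i$-th term of the sum has first derivative $-P_i(\rho_i)$ and second derivative $\rho_iP_i'(\rho_i)/\alpha_i>0$. It tends to $+\infty$ as $\alpha_i\to0$, because $P_i(z)\ge P_i(1)z$ for $z\ge1$. Thus $\Phi(n,\cdot)$ has exactly one critical point, a nondegenerate minimum. The Lagrange condition is the last relation in \eqref{closure}. Therefore
\begin{equation}\label{min}
E(n)=\min_\alpha\Phi(n,\alpha),
\end{equation}
and (3) follows from the implicit function theorem. Since $\Phi$ is jointly convex, $E$ is convex on $(0,\infty)^N$.

In any state, $\alpha_j\ge1/N$ for some $j$. Then $p_j\le P_j(Nn_j)$, and $|p_i-p_j|\le C$ for all $i$. So states are locally bounded in terms of $n$. Limits of states are states, and hence every $n\in\R_+^N$ has one.

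Let $(\alpha,p)$ and $(\alpha',p')$ be two states of $n$, and set $\zeta=\alpha-\alpha'$. From $\alpha_i\rho_i=\alpha_i'\rho_i'$ we get $(p_i-p_i')\zeta_i\le0$ for each $i$. On the other hand,
\[
(p-p')\cdot\zeta=\int_0^1D^2F(\alpha'+s\zeta)(\zeta,\zeta)\,ds\ge0.
\]
So all these terms vanish. By \eqref{CS}, $\partial_iF-\partial_jF$ has the same value at $\alpha$ and $\alpha'$, which gives $p-p'=c(1,\dots,1)$. If $c\ne0$, then $\zeta=0$, and $\alpha_i\rho_i=\alpha_i\rho_i'$ fails for any $i$ with $\alpha_i>0$. Hence $p$ is unique. It is continuous because it is locally bounded and has a closed graph.

Where $p_i>0$ we have $\alpha_i=n_i/\rho_i$. The factors $p_i$ and $H_i(\rho_i)$ are continuous and vanish where $p_i=0$. It follows that $\alpha_ip_i$ and $\alpha_iH_i(\rho_i)$ are continuous functions of $n$. If $n_i=0$, then $\alpha_i=0$ or $p_i=0$. This proves (1).

By \eqref{closure} and convexity, $\alpha$ attains the maximum that defines $\Pi(p)$. Thus $F(\alpha)=\alpha\cdot p-\Pi(p)$. So $E$ is well defined and continuous, and therefore convex on $\R_+^N$. Finally, for $\rho\ge2$, (H1) gives
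\[
H_i(\rho)\ge\rho\int_{\rho/2}^\rho P_i(z)z^{-2}\,dz\ge2^{-\gamma}P_i(\rho).
\]
Hence $p_i\le\alpha\cdot p+C\le C(1+E)$.
\end{proof}

Where $\alpha$ is not unique we take the lexicographically smallest value. This is a Borel function of $n$, because the set of states is closed.

We record two consequences for the truncated laws. First, by local boundedness and uniqueness,
\begin{equation}\label{same}
\text{on a bounded set of masses, $p$, $\rho$ and $E$ are unchanged by the truncation for small $\e$.}
\end{equation}
Second, \eqref{trunc} and \eqref{min} give $E_\e\le E$ on $(0,\infty)^N$. Applying Jensen's inequality to $E$ and to $(n,m)\mapsto|m|^2/n$, we obtain
\begin{equation}\label{init}
\int_\Omega\Big(\sum_i\frac{|m_i^{0,\e}|^2}{2n_i^{0,\e}}+E_\e(n^{0,\e})\Big)\le\mathcal E_0+C\e,\qquad
\int_\Omega\frac{|\nabla n_i^{0,\e}|^2}{n_i^{0,\e}}\le C.
\end{equation}

\begin{lemma}[Dissipation and global pressure]\label{lem:diss}
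Let $n\in H^1(\Omega)^N$ take its values in a compact subset of $(0,\infty)^N$, and put $\cD=\sum_i\nabla n_i\cdot\nabla g_i$. Then $\cD\ge0$ and, almost everywhere,
\begin{equation}\label{press}
|\alpha_i\nabla p_i|^2\le\gamma\,\alpha_ip_i\,\cD,\qquad\big|\nabla\sqrt{1+p_i}\big|^2\le C\cD.
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla n_i=\rho_i\nabla\alpha_i+\alpha_i\nabla p_i/P_i'(\rho_i)$ and $\sum_i\nabla\alpha_i=0$. With \eqref{chain} and \eqref{closure}, this gives
\[
\cD=\sum_{l=1}^dD^2F(\alpha)(\partial_l\alpha,\partial_l\alpha)+\sum_i\frac{\alpha_i|\nabla p_i|^2}{\rho_iP_i'(\rho_i)}.
\]
Both sums are nonnegative. By (H1), $\sum_i\alpha_i|\nabla p_i|^2/p_i\le\gamma\cD$, which is the first inequality. By \eqref{CS}, $|\nabla(p_i-p_j)|^2\le C\cD$.

The global pressure $\Pi=\alpha\cdot p-F(\alpha)$ satisfies $\nabla\Pi=\sum_j\alpha_j\nabla p_j$, so $|\nabla\Pi|^2\le\gamma(\alpha\cdot p)\cD$. Now write
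\[
\nabla p_i=\nabla\Pi+\sum_j\alpha_j\nabla(p_i-p_j).
\]
Since $\alpha\cdot p\le p_i+C$, we get $|\nabla p_i|^2\le C(1+p_i)\cD$.
\end{proof}

The third lemma concerns a single phase. We call $(n,u)$ a \emph{regular pair} with viscosity $\nu$ and force $f\in L^1(Q_T)$ if
\begin{gather*}
n>0,\qquad n,\ 1/n\in L^\infty(Q_T),\qquad n\in L^\infty(0,T;H^1)\cap C([0,T];L^2),\\
u\in L^2(0,T;H^1)\cap L^4(Q_T)\cap C_{\rm weak}([0,T];L^2),
\end{gather*}
and \eqref{mass}--\eqref{mom} hold in the sense of distributions with right-hand side $f$.

\begin{lemma}[Chain rule in the velocity]\label{lem:renorm}
Let $(n,u)$ be a regular pair, and let $\beta\in C^2(\R^d)$ have bounded gradient $\beta'$ and bounded Hessian $\beta''$. For every smooth scalar function $\varphi$ and every $t\in[0,T]$,
\begin{equation}\label{ren}
\Big[\int_\Omega n\beta(u)\varphi\Big]_0^t
=\int_{Q_t}\Big(n\beta(u)(\partial_t\varphi+u\cdot\nabla\varphi)-2\nu nD(u):\nabla\big(\varphi\beta'(u)\big)+\varphi\beta'(u)\cdot f\Big).
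\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_tn=-u\cdot\nabla n-n\di u\in L^{4/3}(Q_T)$. By mollification, the momentum equation can be tested with any bounded $\psi$ that is compactly supported in time and satisfies $\partial_t\psi\in L^{4/3}$ and $\nabla\psi\in L^2$. Taking $\psi=\phi/n$ with $\phi$ smooth gives
\[
\partial_tu=2\nu\di D(u)+Z,\qquad Z=-(u\cdot\nabla)u+2\nu D(u)\nabla\log n+f/n\in L^1(Q_T).
\]
Let $u_r$ and $Z_r$ be mollifications in $x$. Both $n$ and $u_r$ are absolutely continuous in $t$ for almost every $x$. Therefore
\[
\Big[\int_\Omega n\beta(u_r)\varphi\Big]_0^t
=\int_{Q_t}\Big(\beta(u_r)\,\partial_t(n\varphi)-2\nu D(u_r):\nabla\big(n\varphi\beta'(u_r)\big)+n\varphi\beta'(u_r)\cdot Z_r\Big).
\]
Let $r\to0$. Then $u_r\to u$ in $L^4(Q_T)\cap L^2(0,T;H^1)$, and also in $L^2(\Omega)$ at each time. Moreover $Z_r\to Z$ in $L^1$, and $\beta'(u_r)$, $\beta''(u_r)$ converge boundedly in measure. So the identity holds with $u$ and $Z$ in place of $u_r$ and $Z_r$. The two terms containing $D(u)\nabla n$ cancel. Finally,
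\[
\beta(u)\partial_tn-n\beta'(u)\cdot(u\cdot\nabla)u=-\di\big(nu\beta(u)\big),
\]
where every term is integrable. An integration by parts gives \eqref{ren}.
\end{proof}

\section{A priori estimates}\label{sec:est}

In this section $(n_i,w_i)$ solves the scheme on an interval $[0,T')$ with $T'\le T$.

\subsection{Pointwise bounds on the masses}

\begin{lemma}\label{lem:max}
The functions $n_i$ and $1/n_i$ are bounded on $Q_{T'}$ by a constant that depends only on $T$, $d$, $\kappa$, their initial bounds and $\|w_i\|_{L^q(Q_{T'})}$.
\end{lemma}

\begin{proof}
We drop the index $i$. For $0<t\le T$, the heat semigroup $S(t)=e^{\kappa t\Delta}$ satisfies
\[
\|S(t)\di z\|_\infty\le Ct^{-\frac12-\frac d{2q}}\|z\|_q,\qquad
\|S(t)z\|_\infty\le Ct^{-\frac dq}\|z\|_{q/2}.
\]
Since $q>d+2$, the first power of $t$ belongs to $L^{q'}(0,T)$ and the second to $L^{(q/2)'}(0,T)$. On an interval $I=[t_0,t_0+\tau]\subset[0,T')$, Duhamel's formula and H\"older's inequality give
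\[
\sup_I\|n\|_\infty\le\|n(t_0)\|_\infty+C\tau^{\frac12-\frac{d+2}{2q}}\|w\|_{L^q(Q_{T'})}\sup_I\|n\|_\infty.
\]
So the supremum at most doubles on intervals of a fixed length, which gives the upper bound. Next, $\ell=\log n$ satisfies
\[
\partial_t\ell-\kappa\Delta\ell=-\di w+\kappa|\nabla\ell|^2-w\cdot\nabla\ell\ge-\di w-\frac{|w|^2}{4\kappa}.
\]
As $S(t)$ preserves order, $\ell\ge\min\ell(0)-C\|w\|_{L^q(Q_{T'})}-C\|w\|_{L^q(Q_{T'})}^2$.
\end{proof}

\subsection{Estimates on the velocities and the pressures}

\begin{prop}\label{prop:est}
There is $M_0(\e)$ such that, for $M\ge M_0(\e)$,
\begin{gather}
\sup_t\int_\Omega\Big(\sum_i\big(n_i+n_i|u_i|^2+|\nabla\sqrt{n_i}|^2\big)+E_\e(n)\Big)
+\int_{Q_{T'}}\Big(\cD+\sum_in_i\big(|\nabla u_i|^2+\e|u_i|^4\big)\Big)\le C,\label{est}\\
\sup_t\int_\Omega n_i|w_i|^2+\delta\int_{Q_{T'}}|w_i|^q\le C.\label{estw}
\end{gather}
\end{prop}

\begin{proof}
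The total masses are conserved. Fix a phase and drop its index. Take $\varphi=w(t)$ in \eqref{S3}, and multiply \eqref{veq} by $v$. Since $\nabla v$ is symmetric, we find
\begin{gather*}
\dt\int_\Omega\tfrac12n|w|^2+\int_\Omega n\big(2\nu D(u)-\kappa\nabla u^T\big):(\nabla u+\kappa\nabla v)=\int_\Omega f\cdot w,\\
\dt\int_\Omega\tfrac12n|v|^2=\int_\Omega nD(u):\nabla v.
\end{gather*}
With $W=\nabla u-D(u)$, the matrix product in the first line equals
\[
(2\nu-\kappa)|D(u)|^2+\kappa|W|^2+\kappa(2\nu-\kappa)D(u):\nabla v.
\]
Because $2\nu-\kappa\ge\kappa$, it follows that
\begin{equation}\label{kappa}
\dt\int_\Omega\tfrac12n\big(|w|^2+\kappa(2\nu-\kappa)|v|^2\big)+\kappa\int_\Omega n|\nabla u|^2\le\int_\Omega f\cdot w.
\end{equation}

We sum over the phases and examine each part of $f_i$. For the pressure, we multiply each equation \eqref{S1} by the enthalpy of its phase. By \eqref{chain} and Lemma \ref{lem:closure}(3),
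\begin{equation}\label{work}
\sum_i\int_\Omega\alpha_i\nabla p_i\cdot w_i=\sum_i\int_\Omega g_i(\partial_tn_i-\kappa\Delta n_i)=\dt\int_\Omega E_\e(n)+\kappa\int_\Omega\cD.
\end{equation}
This uses that $\kappa$ is the same for all phases, even though the $\nu_i$ differ.

For the cubic term, we use $|\di(|u|^2u)|\le(2+\sqrt d)|u|^2|\nabla u|$, Young's inequality and the restriction on $\e$:
\[
-\e\int_\Omega n|u|^2u\cdot w=-\e\int_\Omega n|u|^4+\e\kappa\int_\Omega n\di(|u|^2u)
\le-\frac\e2\int_\Omega n|u|^4+\frac\kappa2\int_\Omega n|\nabla u|^2.
\]
Now put
\[
\mathcal H=\int_\Omega\Big(\sum_i\tfrac12n_i\big(|w_i|^2+\kappa(2\nu_i-\kappa)|v_i|^2\big)+E_\e(n)\Big).
\]
Then $\sum_i\int n_i|u_i|^2\le4\mathcal H$. Since $K_{ij}\le kn_i$ and $K_{ij}\le k\sqrt{n_in_j}$, the body force and the friction contribute at most $C(1+\mathcal H)$. Altogether,
\[
\mathcal H'+\int_\Omega\Big(\kappa\cD+\sum_i\big(\tfrac\kappa2n_i|\nabla u_i|^2+\tfrac\e2n_i|u_i|^4+\delta|w_i|^q\big)\Big)\le C(1+\mathcal H).
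\]
The projections of $w_i^{0,\e}$ converge uniformly as $M\to\infty$, so \eqref{init} gives $\mathcal H(0)\le C$ for large $M$. Gronwall's lemma concludes the proof.
\end{proof}

\begin{cor}\label{cor}
Let $n$ take its values in a compact subset of $(0,\infty)^N$, and suppose that $(n,u)$ satisfies \eqref{est} with $T'=T$. Then $\sqrt{1+p_i}$ is bounded by $C$ in $L^\infty(0,T;L^2)$, in $L^2(0,T;H^1)$ and in $L^{2+4/d}(Q_T)$. Moreover,
\begin{equation}\label{Gest}
\|G_i\|_{L^1(Q_T)}\le C,\qquad\|G_i/\sqrt{n_i}\|_{L^2(Q_T)}\le C(1+A_\e)^{1/2}.
\end{equation}
\end{cor}

\begin{proof}
The first two bounds come from Lemma \ref{lem:closure}(2) and \eqref{press}. The third follows by the Gagliardo--Nirenberg inequality. For \eqref{Gest}, use (H3) and the first inequality in \eqref{press}, with $\alpha_ip_i\le p_i$ for the first bound and $\alpha_ip_i\le A_\e n_i$ for the second.
\end{proof}

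\section{Existence of approximate solutions}\label{sec:exist}

We shall use the following result of Simon.

\begin{lemma}[{\cite[Corollary 4]{Si}}]\label{lem:simon}
Let $X\subset B\subset Y$ be Banach spaces, the first embedding being compact. A family bounded in $L^2(0,T;X)$ whose time derivatives are bounded in $L^1(0,T;Y)$ is relatively compact in $L^2(0,T;B)$. A family bounded in $L^\infty(0,T;X)$ whose time derivatives are bounded in $L^\infty(0,T;Y)$ is relatively compact in $C([0,T];B)$.
\end{lemma}

\begin{prop}\label{prop:gal}
For $M\ge M_0(\e)$ the scheme has a solution on $[0,T]$.
\end{prop}

\begin{proof}
Given $w_i\in C([0,\tau];X_M)$, the linear parabolic equation \eqref{S1} has a unique solution $n_i$, which is smooth in $x$. By the maximum principle it is bounded below by a positive constant, uniformly for $w_i$ in a bounded set. By the usual $H^s$ energy estimates, the map $w_i\mapsto n_i\in C([0,\tau];C^2(\Omega))$ is Lipschitz on bounded sets.

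In \eqref{S3}, the form $\int n_i\,\partial_tw_i\cdot\varphi$ is a scalar product on $X_M$, and the pressure term can be written as $\int g_i\di(n_i\varphi)$. Hence \eqref{S3} has the form $\partial_tw=\mathcal N(t,n,w)$, where $\mathcal N$ is continuous, and locally Lipschitz in $(n,w)\in C^2(\Omega)^N\times X_M^N$ as long as $\min n_i>0$. Picard's iteration gives a solution on a maximal interval $[0,T')$.

By \eqref{estw} and Lemma \ref{lem:max}, $n_i$ is bounded below on this interval. By \eqref{estw} again, $w_i$ is bounded in $X_M$. Then $n_i$ is bounded in every $H^s$, and $\partial_tw_i$ is bounded. So the solution extends to $T'$, and beyond $T'$ if $T'<T$.
\end{proof}

\begin{prop}\label{prop:M}
Fix $\e$ and $\delta$. Along a subsequence $M\to\infty$, the masses and the velocities converge in $L^2(Q_T)$. Each limit $(n_i,u_i)$ is a regular pair with viscosity $\nu_i$, initial data $(n_i^{0,\e},m_i^{0,\e})$ and force
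\begin{equation}\label{feps}
f_i=G_i-\e n_i|u_i|^2u_i+R_i,\qquad\|R_i\|_{L^1(Q_T)}\le C\delta^{1/q}.
\end{equation}
The limit satisfies \eqref{est} with $T'=T$.
\end{prop}

\begin{proof}
In this proof, bounds may depend on $\e$ and $\delta$. By \eqref{estw} and Lemma \ref{lem:max}, the vectors $n^M$ stay in a compact subset of $(0,\infty)^N$. By \eqref{est}, $n_i^M$ is bounded in $L^\infty(0,T;H^1)$, and $u_i^M$ is bounded in
\[
L^\infty(0,T;L^2)\cap L^2(0,T;H^1)\cap L^4(Q_T).
\]
Equation \eqref{mass} bounds $\partial_tn_i^M$ in $L^\infty(0,T;H^{-1})$. Along a subsequence, Lemma \ref{lem:simon} gives $n_i^M\to n_i$ in $C([0,T];L^2)$ and almost everywhere, and $u_i^M\rightharpoonup u_i$ in $L^2(0,T;H^1)$.

For a fixed trigonometric polynomial $\varphi$, \eqref{S2} bounds $\dt\int n_i^Mu_i^M\cdot\varphi$ in $L^{q'}(0,T)$. Hence $n_i^Mu_i^M\to n_iu_i$ in $C_{\rm weak}([0,T];L^2)$, and therefore strongly in $L^2(0,T;H^{-1})$. It follows that $\int_{Q_T}n_i^M|u_i^M|^2\to\int_{Q_T}n_i|u_i|^2$, and then that $\int_{Q_T}n_i^M|u_i^M-u_i|^2\to0$. So $u_i^M\to u_i$ in $L^2(Q_T)$, and in $L^3(Q_T)$ by interpolation.

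This allows us to pass to the limit in the convective, viscous, friction and cubic terms. The pressure force is linear in $\nabla n^M$, with coefficients continuous in $n^M$, so it converges weakly in $L^2$. By \eqref{estw}, the term $-\delta|w_i^M|^{q-2}w_i^M$ has norm at most $C\delta^{1/q}$ in $L^{q'}(Q_T)$. We let $R_i$ be its weak limit. Finally, $\cD$ is a nonnegative quadratic form in $\nabla n$ with coefficients continuous in $n$, so \eqref{est} passes to the limit by lower semicontinuity.
\end{proof}

The work $\int R_i\cdot u_i$ has no sign and need not be small. We therefore test the momentum equation with a bounded truncation of $u_i$, and choose $\delta$ afterwards. Fix a smooth function $\vartheta:\R\to[0,1]$ with $\vartheta=1$ on $(-\infty,0]$, $\vartheta=0$ on $[2,\infty)$ and $|\vartheta'|\le1$. Put
\[
L_\e=\e^{-3/2}(1+A_\e)^{1/2},\qquad\theta_\e(r)=\vartheta\big(\e\log(r/L_\e)\big),\qquad
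\beta_\e(z)=\int_0^{|z|}r\theta_\e(r)\,dr.
\]
Then $\theta_\e=1$ on $[0,L_\e]$ and $r|\theta_\e'(r)|\le\e$. The gradient $\beta_\e'(z)=\theta_\e(|z|)z$ is smooth and has compact support. We now fix $\delta=\delta(\e)$ by
\begin{equation}\label{delta}
\delta^{1/q}\big(1+\|\beta_\e'\|_\infty\big)=\e.
\end{equation}

\begin{prop}\label{prop:EI}
With this choice, the solution given by Proposition \ref{prop:M} satisfies, for all $t\in[0,T]$,
\begin{multline}\label{EIe}
\int_\Omega\Big(\sum_in_i\beta_\e(u_i)+E_\e(n)\Big)(t)
+\int_{Q_t}\Big(\sum_i2\nu_i\theta_\e(|u_i|)n_i|D(u_i)|^2+\tfrac12\sum_{i,j}K_{ij}|u_i-u_j|^2\Big)\\
\le\mathcal E_0+\sum_i\int_{Q_t}n_iu_i\cdot b+C\e.
\end{multline}
\end{prop}

\begin{proof}
Apply \eqref{ren} to each phase with $\beta=\beta_\e$ and $\varphi=1$. Since $r|\theta_\e'|\le\e$,
\[
D(u_i):\nabla\beta_\e'(u_i)\ge\theta_\e(|u_i|)|D(u_i)|^2-\e|\nabla u_i|^2.
\]
By \eqref{est}, the last term contributes at most $C\e$. The cubic part of $f_i$ contributes a nonpositive term. By \eqref{feps} and \eqref{delta}, the contribution of $R_i$ is at most $C\e$. For $G_i$, the bounds \eqref{est} and \eqref{Gest} give
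\[
\int_{Q_T}\big|(u_i-\beta_\e'(u_i))\cdot G_i\big|
\le\frac1{L_\e}\Big(\int_{Q_T}n_i|u_i|^4\Big)^{1/2}\Big\|\frac{G_i}{\sqrt{n_i}}\Big\|_{L^2(Q_T)}\le C\e.
\]
So we may replace $\beta_\e'(u_i)\cdot G_i$ by $u_i\cdot G_i$. The function $n$ belongs to $W^{1,4/3}(Q_T)$ and has values in a compact subset of $(0,\infty)^N$, so $\partial_tE_\e(n)=\sum_ig_i\partial_tn_i$. Using \eqref{mass}, \eqref{chain} and the symmetry of $K$, we get
\[
\sum_i\int_{Q_t}u_i\cdot G_i=-\Big[\int_\Omega E_\e(n)\Big]_0^t+\int_{Q_t}\Big(\sum_in_iu_i\cdot b-\tfrac12\sum_{i,j}K_{ij}|u_i-u_j|^2\Big).
\]
We conclude with \eqref{init} and the inequality $\beta_\e(z)\le|z|^2/2$.
\end{proof}

\section{Compactness properties}\label{sec:compact}

From now on, $(n^\e,u^\e)$ denotes the solution of Proposition \ref{prop:M} with $\delta=\delta(\e)$. We put $\TT_i^\e=\sqrt{n_i^\e}\nabla u_i^\e$. By \eqref{est}, \eqref{feps} and \eqref{delta},
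\begin{equation}\label{small}
\|f_i^\e-G_i^\e\|_{L^1(Q_T)}\le\Big(\e\int_{Q_T}n_i^\e|u_i^\e|^4\Big)^{3/4}\Big(\e\int_{Q_T}n_i^\e\Big)^{1/4}+C\e\le C\e^{1/4}.
\end{equation}

\begin{prop}\label{prop:comp}
There are functions $n_i$, $u_i$ and $\widetilde\TT_i$ such that, with $p=p(n)$ and along a subsequence $\e\to0$,
\begin{align}
n_i^\e&\to n_i&&\text{in }C([0,T];L^1)\text{ and a.e.},\label{c1}\\
n_i^\e u_i^\e&\to n_iu_i&&\text{in }L^1(Q_T)\text{ and a.e.},\label{c2}\\
\sqrt{1+p_i^\e}&\to\sqrt{1+p_i}&&\text{in }L^2(Q_T)\text{ and a.e.},\label{c3}\\
\big(\nabla\sqrt{n_i^\e},\nabla\sqrt{1+p_i^\e},\TT_i^\e\big)&\rightharpoonup\big(\nabla\sqrt{n_i},\nabla\sqrt{1+p_i},\widetilde\TT_i\big)&&\text{weakly in }L^2(Q_T).\label{c4}
\end{align}
The limits have property (1) of Definition \ref{def}.
\end{prop}

\begin{proof}
Fix $s>1+d/2$. We apply Lemma \ref{lem:simon} with $X=W^{1,1}(\Omega)$, $B=L^1(\Omega)$ and $Y=H^{-s}(\Omega)$. By \eqref{est}, both $\nabla n_i^\e=2\sqrt{n_i^\e}\nabla\sqrt{n_i^\e}$ and $n_i^\e u_i^\e$ are bounded in $L^\infty(0,T;L^1)$. With \eqref{mass}, this gives \eqref{c1}, and hence $\sqrt{n_i^\e}\to\sqrt{n_i}$ in $C([0,T];L^2)$.

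The gradient
\[
\nabla(n_i^\e u_i^\e)=\sqrt{n_i^\e}\,\TT_i^\e+2\sqrt{n_i^\e}u_i^\e\otimes\nabla\sqrt{n_i^\e}
\]
is bounded in $L^2(0,T;L^1)$. The momentum equation, \eqref{Gest} and \eqref{small} bound $\partial_t(n_i^\e u_i^\e)$ in $L^1(0,T;H^{-s})$. So $n_i^\e u_i^\e$ converges in $L^1(Q_T)$ and almost everywhere to some $m_i$. Fatou's lemma, applied to $|n_i^\e u_i^\e|^2/n_i^\e$, shows that $m_i=0$ almost everywhere on $\{n_i=0\}$ and that $|m_i|^2/n_i\in L^\infty(0,T;L^1)$. We set $u_i=m_i/n_i$ on $\{n_i>0\}$ and $u_i=0$ elsewhere. This gives \eqref{c2}.

By \eqref{c1}, \eqref{same} and Lemma \ref{lem:closure}, $p^\e\to p(n)$ almost everywhere. The $L^{2+4/d}$ bound of Corollary \ref{cor} then gives \eqref{c3}. The remaining statements follow from \eqref{est} and Corollary \ref{cor} by weak compactness.
\end{proof}

\section{Study of the limit}\label{sec:limit}

Let $(\alpha,p)$ be the state of $n$, so that \eqref{closure} holds. Put $\omega_i=\{n_i>0\}$ and $\TT_i=\mathbf 1_{\omega_i}\widetilde\TT_i$. By Proposition \ref{prop:comp}, \eqref{same} and Lemma \ref{lem:closure},
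\begin{equation}\label{ae}
u_i^\e\to u_i\quad\text{and}\quad\alpha_i^\e\to\alpha_i\qquad\text{almost everywhere on }\omega_i.
\end{equation}
Outside $\omega_i$ we know nothing about $u_i^\e$, so every term has to be shown to be small there.

\begin{prop}\label{prop:lim}
Let $h:\R^d\to\R$ be bounded and continuous. Then
\begin{align*}
\sqrt{n_i^\e}\,h(u_i^\e)&\to\sqrt{n_i}\,h(u_i)&&\text{in }L^2(Q_T),\\
\big(n_i^\e,\,n_i^\e u_i^\e\big)h(u_i^\e)&\to\big(n_i,\,n_iu_i\big)h(u_i)&&\text{in }L^1(Q_T),\\
f_i^\e\,h(u_i^\e)&\rightharpoonup G_i\,h(u_i)&&\text{weakly in }L^1(Q_T).
\end{align*}
\end{prop}

\begin{proof}
We use a consequence of dominated convergence. Suppose that $a_\e\to a$ in $L^r$ with $r<\infty$, that $a=0$ outside a set $\omega$, and that $c_\e$ is bounded and converges to $c$ almost everywhere on $\omega$. Then $a_\e c_\e\to ac$ in $L^r$. With $\omega=\omega_i$, this proves the first two lines and deals with the body force.

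For the friction, take $a_\e=n_l^\e u_l^\e$, $c_\e=K_{ij}(n^\e)/n_l^\e$ and $\omega=\omega_l$, where $l\in\{i,j\}$. We get $K_{ij}(n^\e)u_l^\e\to K_{ij}(n)u_l$ in $L^1$. This limit vanishes outside $\omega_i$, so we may also multiply by $h(u_i^\e)$.

In view of \eqref{small}, only the pressure force remains. On $\omega_i$ we write
\[
h(u_i^\e)\,\alpha_i^\e\nabla p_i^\e=\Big(2h(u_i^\e)\,\alpha_i^\e\sqrt{1+p_i^\e}\Big)\nabla\sqrt{1+p_i^\e}.
\]
The first factor converges strongly in $L^2(\omega_i)$ by \eqref{c3} and \eqref{ae}, and the second converges weakly. So the product converges weakly in $L^1(\omega_i)$ to $h(u_i)\alpha_i\nabla p_i$.

On the complement we use the degenerate estimate in \eqref{press}:
\[
\int_{Q_T\setminus\omega_i}|\alpha_i^\e\nabla p_i^\e|\le C\Big(\int_{Q_T\setminus\omega_i}\alpha_i^\e p_i^\e\Big)^{1/2}.
\]
The right-hand side tends to zero. Indeed, $\alpha_i^\e p_i^\e\to0$ almost everywhere on this set by Lemma \ref{lem:closure}(1), and $p_i^\e$ converges in $L^1$. Finally, $\alpha_i\nabla p_i=0$ almost everywhere outside $\omega_i$. This is because $\alpha_i=0$ or $p_i=0$ there, and $\nabla p_i=0$ almost everywhere on $\{p_i=0\}$.
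\end{proof}

\subsection{Proof of Theorem \ref{thm}}

The mass balance and its initial condition follow from \eqref{c1} and \eqref{c2}. For the next two steps we fix a phase and drop its index. Choose $\eta\in C_c^\infty(\R^d)$ equal to $1$ near $0$, fix a coordinate $l\in\{1,\dots,d\}$, and put $B_\lambda(z)=z_l\,\eta(z/\lambda)$ for $\lambda\ge1$. This function has compact support, and
\[
|B_\lambda(z)|\le C|z|,\qquad|B_\lambda'|\le C,\qquad|B_\lambda''|\le C/\lambda.
\]
As $\lambda\to\infty$, $B_\lambda(z)\to z_l$, and $B_\lambda'(z)$ tends to the $l$-th basis vector.

\smallskip
\emph{The velocity gradient.} For each $\e$,
\[
\nabla\big(n^\e B_\lambda(u^\e)\big)=\sqrt{n^\e}\,(\TT^\e)^TB_\lambda'(u^\e)+2\sqrt{n^\e}B_\lambda(u^\e)\nabla\sqrt{n^\e}.
\]
By Proposition \ref{prop:lim} and \eqref{c4}, each term on the right is the product of a strongly and a weakly convergent sequence in $L^2$. So the identity holds for $(n,u,\TT)$. Letting $\lambda\to\infty$ by dominated convergence gives the $l$-th row of \eqref{compat}.

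\smallskip
\emph{The momentum equation.} Apply \eqref{ren} with $\beta=B_\lambda$, $t=T$ and a scalar function $\varphi\in C_c^\infty([0,T)\times\Omega)$. By \eqref{est}, the term containing $B_\lambda''$ is at most $C\|\varphi\|_\infty/\lambda$, uniformly in $\e$. Along a subsequence, the initial masses and momenta converge in $L^1$ and almost everywhere. Set $u^0=m^0/n^0$ where $n^0>0$, and $u^0=0$ elsewhere. Letting $\e\to0$ with the help of Proposition \ref{prop:lim} and \eqref{c4}, we obtain
\begin{multline*}
\Big|\int_\Omega n^0B_\lambda(u^0)\varphi(0)
+\int_{Q_T}\Big(nB_\lambda(u)(\partial_t\varphi+u\cdot\nabla\varphi)\\
-2\nu\sqrt n\,B_\lambda'(u)\cdot\TT^s\nabla\varphi+\varphi B_\lambda'(u)\cdot G\Big)\Big|\le\frac C\lambda\|\varphi\|_\infty.
\end{multline*}
The functions $m^0$, $n|u|$, $n|u|^2$, $\sqrt n\,|\TT|$ and $G$ are integrable. Letting $\lambda\to\infty$ by dominated convergence gives the $l$-th component of \eqref{weak}.

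\smallskip
\emph{The energy inequality.} We let $\e\to0$ in \eqref{EIe}. Since $L_\e\to\infty$, \eqref{ae} implies that at almost every point of $\omega_i$ we have $\theta_\e(|u_i^\e|)=1$ and $\beta_\e(u_i^\e)=|u_i^\e|^2/2$ for small $\e$. Also $E_\e(n^\e)\to E(n)$ almost everywhere, by \eqref{same}. All integrands on the left of \eqref{EIe} are nonnegative. Fatou's lemma therefore handles the energy at almost every time. It also handles the friction, since $K_{ij}(n)=0$ outside $\omega_i\cap\omega_j$. For the viscous term,
\[
\mathbf 1_{\omega_i}\,\theta_\e(|u_i^\e|)^{1/2}\,(\TT_i^\e)^s\rightharpoonup\TT_i^s\qquad\text{weakly in }L^2(Q_T),
\]
and the norm is weakly lower semicontinuous. The right-hand side converges by \eqref{c2}. This proves \eqref{EI}, and with it Theorem \ref{thm}. \qed

\end{document}
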